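\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sim}{\mathrm{Sim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}

\title{Conformal attractors, stable continua, and solenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the mixing hyperbolic attractors on whose unstable bundle the derivative acts conformally. Such an attractor is a manifold or is locally the product of a Euclidean space and a Cantor set. Unless it is expanding, it is partitioned into finite quotients of compact connected abelian groups, which the dynamics permutes by affine maps. Local connectivity is not assumed, and there is no condition on the stable direction. The results apply, in particular, to all mixing hyperbolic attractors of holomorphic embeddings in complex dimension two.
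\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{hyperbolic attractor} is a compact hyperbolic set $\X$ of a $C^1$ embedding $f$ that contains the unstable manifolds of its points. It is a Smale space whose unstable leaves are manifolds. Its local topology is therefore decided by its \emph{stable leaves}, the intersections of $\X$ with the stable manifolds. We consider only mixing attractors, as the spectral decomposition allows, and we denote by $k\ge 1$ the dimension of the unstable leaves.

Two extreme cases are classical. If the stable leaves are totally disconnected, the attractor is called \emph{expanding}; these attractors were described by R.~Williams~\cite{Wi}. If the stable leaves are whole stable manifolds, then $f$ is an Anosov diffeomorphism. Little is known between the extremes. The following question goes back to S.~Smale~\cite{Sm}.

\begin{question}\label{q}
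Is every hyperbolic attractor locally homeomorphic to a Euclidean space, or to the product of a Euclidean space and a Cantor set?
\end{question}

V.~Nekrashevych~\cite{Ne} asked the related question whether a connected and locally connected Smale space must be conjugate to an Anosov diffeomorphism. He proved this for pinched spectrum and in codimension one, extending theorems of M.~Brin and A.~Manning~\cite{BM} and of J.~Franks and S.~Newhouse~\cite{Fr,Nh}. His method is to build a covering with a global product structure and to study its deck group. Without local connectivity such a covering need not exist, and the stable leaves could a priori contain very irregular continua.

The closest result we know that does not assume local connectivity is due to A.~Brown~\cite{Br}: if $k=1$, then the attractor is expanding or is conjugate to an automorphism of a solenoid. We treat every $k$, under a condition that is automatic for $k=1$.

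\begin{defi}
An attractor is \emph{conformal} if its unstable bundle has a continuous Riemannian metric for which $Df$ is a similarity on each fiber.
\end{defi}

The ratio of the similarity may vary from point to point. If $f$ is holomorphic and the unstable bundle has complex dimension one, then the attractor is conformal. This covers all attractors other than sinks in complex dimension two.

Our first theorem answers Question~\ref{q} for this class.

\begin{theorem}\label{th:local}
Let $(\X,f)$ be a mixing conformal attractor. There is an integer $d\ge0$ such that every stable leaf is homeomorphic to the product of $\R^d$ and a totally disconnected space. Either $\X$ is a topological manifold, or every point of $\X$ has a neighborhood homeomorphic to the product of $\R^{k+d}$ and a Cantor set.
\end{theorem}

So the stable leaves are never carpets, dendrites or pseudo-arcs, and all their components have the same dimension.

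We also find the global structure. An \emph{infra-solenoid} is the quotient of a compact connected finite-dimensional abelian group by a finite group of affine maps acting freely. A map of infra-solenoids is \emph{affine} if it is induced by an affine map of the groups.

\begin{theorem}\label{th:global}
Let $(\X,f)$ be a mixing conformal attractor that is not expanding.
\begin{enumerate}
\item The unstable leaves can be identified with $\R^k$, continuously up to similarity, so that $f$ and all stable holonomies are locally similarities.
\item The closures in $\X$ of the connected components of the stable leaves form a partition of $\X$. They are infra-solenoids of one dimension $j+d$, where $1\le j\le k$, and $f$ maps each of them affinely onto another.
\item If $j=k$, then $\X$ itself is an infra-solenoid and $f$ is affine.
\end{enumerate}
\end{theorem}

For $k=1$ we must have $j=k$, which explains Brown's dichotomy. For $k\ge2$ the partition can be nontrivial. For example, the product of a hyperbolic automorphism of the two-torus with the expanding attractor derived from it is conformal, and has $k=2$ and $j=d=1$.

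The question of Nekrashevych has a positive answer for conformal attractors.

\begin{corollary}\label{cor}
A locally connected mixing conformal attractor is topologically conjugate to a hyperbolic automorphism of a flat manifold.
\end{corollary}

For Anosov diffeomorphisms, rigidity under conformality assumptions was proved by \'E.~Ghys~\cite{Gh}, V.~Sadovskaya~\cite{Sa}, B.~Kalinin and V.~Sadovskaya~\cite{KS}, and recently J.~Zhang~\cite{Zh}. In these works the stable leaves are manifolds from the start. Here that is a large part of what has to be proved.

\begin{remark}
We do not settle Question~\ref{q} or the question of~\cite{Ne} without conformality. Nor do our theorems contain the pinching theorem of~\cite{Ne}, which allows non-conformal expansion but requires local connectivity.
\end{remark}

\subsection*{Structure of the paper}
Section~\ref{s:frames} fixes notation and constructs Euclidean coordinates on the unstable leaves.

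In Section~\ref{s:continua} we show that a single stable continuum forces all holonomies to be similarities. We begin with the argument on shortest chains from~\cite[Section~9]{Ne}. It produces leaves with globally defined holonomy, and its consequences beyond codimension one were left open there. We turn these holonomies into symmetries of the Margulis measure, which then spread to every leaf.

Section~\ref{s:chains} shows that a fine stable chain that nearly closes up, together with its frame, has a translation as its holonomy. The model is the theory of Riemannian foliations of P.~Molino~\cite{Mo} and Y.~Carri\`ere~\cite{Ca}.

In Section~\ref{s:periods} we prove that these translations span a rational vector space of finite dimension. Their real linear relations give coarse coordinates on the stable leaves, as in the cut-and-project construction. In Section~\ref{s:proofs} we make the coordinates exact by a limit in the style of~\cite{Fr}, and we prove the theorems.

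\section{Conformal attractors}\label{s:frames}

\subsection{Holonomies}
Throughout, $(\X,f)$ is a mixing conformal attractor. We write $W_+(x)\subset\X$ and $W_-(x)$ for the stable and unstable leaves of $x$, with their intrinsic topologies. Every leaf is dense in $\X$. For close points $x,y$, let $[x,y]$ be the intersection of the local unstable leaf of $x$ with the local stable leaf of $y$.

For $y\in W_+(x)$, let $h_{x,y}$ be the germ at $x\in W_-(x)$ of the map $u\mapsto f^{-n}[f^ny,f^nu]$, with $n$ large. We have $h_{y,z}h_{x,y}=h_{x,z}$ and $h_{x,x}=\mathrm{id}$. A \emph{holonomy} is a map $h$ from an open subset of an unstable leaf to an unstable leaf whose germ at each point $u$ is $h_{u,h(u)}$. The continuation of a holonomy along a path is unique when it exists.

Let $d_-$ be the Riemannian distance in the unstable leaves, and let $B(x,R)$ denote its balls. On the stable leaves we use the metric $d_+$ built from the internal log-scale in~\cite[Section~3]{Ne}. It satisfies
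\[d_+(fx,fy)=\lambda\, d_+(x,y)\]
for a constant $\lambda<1$. The local product structure gives a constant $L\ge1$ with the following standard properties.
\begin{itemize}
\item[(S1)] For every $R$ there is $\delta>0$ such that if $d_+(x,y)\le\delta$, then $h_{x,y}$ extends to an injective holonomy $h$ on $B(x,R)$, and $d_+(u,hu)\le Ld_+(x,y)$ there.
\item[(S2)] For every $D$ there is $r>0$ such that if $d_+(x,y)\le D$, then $h_{x,y}$ extends to a holonomy $h:B(x,r)\to B(y,1)$ with $d_+(u,hu)\le LD$. If such pairs $(x_n,y_n)$ converge to $(x,y)$ in $\X^2$, then $d_+(x,y)\le LD$ and the holonomies converge to $h_{x,y}$ near $x$. If moreover $x=y$, then $d_+(x_n,y_n)\to0$.
\item[(S3)] There is $c>0$ such that $d_+(x,y)\le c$ and $d_-(x,y)\le c$ imply $x=y$. Closed bounded subsets of leaves are compact. A bounded part of a stable leaf meets a bounded part of an unstable leaf in a finite set.
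\end{itemize}
The constant $L$ does not depend on $R$ or $D$, because conjugation by a power of $f$ reduces (S1) and (S2) to statements about one small rectangle.

A \emph{$\delta$-chain} is a finite sequence in a stable leaf whose consecutive terms are at $d_+$-distance at most $\delta$.

We denote by $\mu$ the Margulis measures on the unstable leaves~\cite{RS}. They are non-atomic Radon measures of full support. Holonomies preserve them, and $f$ multiplies them by a constant greater than one.

\subsection{Frames}
Let $\Sim$ be the group of similarities of $\R^k$. We identify vectors with translations and positive numbers with homotheties.

\begin{defi}
A \emph{frame} at $x$ is a homeomorphism $\varphi:\R^k\to W_-(x)$ with $\varphi(0)=x$ which is $1$-quasiconformal if $k\ge2$, and for which $\varphi^*\mu$ is a multiple of Lebesgue measure if $k=1$. It is \emph{normalized} if
\[\int\max(0,1-|v|)\;d\varphi^*\mu(v)=1.\]
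Frames carry the topology of locally uniform convergence. The set of normalized frames is denoted by $P$.
\end{defi}

For every frame $\varphi$ there is exactly one $t>0$ with $\varphi t\in P$.

For $k\ge2$ we use the following classical facts~\cite{Va,Ri}.
\begin{itemize}
\item[(Q1)] A $1$-quasiconformal map between Euclidean domains is conformal, hence real analytic. A conformal embedding of $\R^k$ into itself is a similarity.
\item[(Q2)] The $K$-quasiconformal embeddings of a domain into $\R^k$ that take prescribed distinct values at two points form a compact family. Such embeddings of a ball are uniformly quasisymmetric on the concentric half ball.
\item[(Q3)] A non-constant locally uniform limit of $K_n$-quasiregular maps with $K_n\to1$ is $1$-quasiregular.
\item[(Q4)] If conformal embeddings of the balls $\{|v|<R_n\}$ into $\R^k$, with $R_n\to\infty$, are tangent to the identity at $0$, then they converge to the identity in $C^1$ on compact sets.
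\end{itemize}

Statements like the next one appear for Anosov systems in~\cite{Gh,Sa}.

\begin{proposition}\label{pr:frames}
\begin{enumerate}
\item Every unstable leaf has a frame, unique up to precomposition with $\Sim$. If $\varphi$ is a frame, then so is $f\varphi$.
\item Written in frames, holonomies are conformal; if $k=1$, they are locally affine.
\item The space $P$ is compact, and $\varphi^*\mu$ depends continuously on $\varphi$. Suppose that $\varphi_n$ and $\psi_n$ converge to one frame, and let $h_n$ be the holonomy extending $u\mapsto[\varphi_n(0),u]$ from a neighborhood of $\psi_n(0)$. Then $\varphi_n^{-1}h_n\psi_n\to\mathrm{id}$ in $C^1$ on compact sets.
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=1$, parts (1) and (2) follow from the properties of $\mu$. So let $k\ge2$ in these two parts.

(1) The local unstable manifolds have a compact family of $C^1$ charts $e_x$, defined on a fixed ball, with $e_x(0)=x$ and $De_x(0)$ isometric. We take the ball so small that the charts are $2$-quasiconformal. Fix $x'\ne x$ in $W_-(x)$. On each compact subset of $W_-(x)$ the dilatation of $e_{f^{-n}x}^{-1}f^{-n}$ tends to $1$. Compose these maps with similarities so that they send $x$ to $0$ and $x'$ to a fixed unit vector. By (Q2) and (Q3), a subsequence converges to a $1$-quasiconformal embedding $\theta:W_-(x)\to\R^k$.

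The maps $\theta f^ne_{f^{-n}x}$ are uniformly quasisymmetric on the half ball, and the preimages of $\theta(x')$ under them tend to $0$. Their images therefore contain arbitrarily large balls about $0$. So $\theta$ is onto, and $\theta^{-1}$ is a frame. Uniqueness follows from (Q1), and $f\varphi$ is a frame since $f$ is conformal on the leaves.

(2) Let $h$ be a holonomy on a small disc. Fix a smooth family of small discs, one centered at each point near $\X$, transverse to the unstable bundle. The holonomy $f^nhf^{-n}$ moves points by $o(1)$. Let $p_n(z)$ be the intersection of the disc centered at $z$ with the local unstable manifold of $f^nhf^{-n}(z)$. Unstable manifolds vary continuously in $C^1$, so $p_n$ is a local diffeomorphism with dilatation $1+o(1)$. The maps $f^{-n}p_nf^n$ have the same dilatation and converge uniformly to $h$. Now apply (Q3) and (Q1).

(3) Let $x_n\to x$, and let $\varphi$ be a frame at $x$. By (S1), the map $u\mapsto[x_n,u]$ extends to an injective holonomy $h'_n$ on larger and larger balls of $W_-(x)$. Choose a frame $\chi_n$ of the leaf $W_-(x_n)$ such that $\chi_n^{-1}h'_n\varphi$ is tangent to the identity at $0$. By (Q4) these maps tend to the identity. Hence $\chi_n\to\varphi$ and $\chi_n^*\mu\to\varphi^*\mu$.

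Any frames at the points $x_n$ have the form $\chi_ng_n$ with $g_n\in\Sim$ and $g_n(0)\to0$. They converge to $\varphi$ exactly when $g_n\to1$. If they and $\varphi$ are normalized, then the ratio of $g_n$ tends to $1$, so a subsequence converges. All the claims follow.
\end{proof}

For $\varphi\in P$, the number $t$ with $f\varphi t\in P$ is less than $1$ and depends continuously on $\varphi$. We write
\[\varphi^{(n)}=f^n\varphi\, t_n\in P.\]
The quotients $t_{n+1}/t_n$ stay in a fixed compact subset of $(0,1)$.

\subsection{Parallel fields}
A \emph{parallel field} assigns a subspace $V(\varphi)\subset\R^k$ to every frame, has closed graph, and satisfies $V(f\varphi)=V(\varphi)$ and $V(\varphi g)=(Dg)^{-1}V(\varphi)$ for $g\in\Sim$. It defines a family of parallel planes in each unstable leaf.

\begin{lemma}\label{lem:fields}
\begin{enumerate}
\item Suppose that a family of subspaces of a finite-dimensional space is indexed by frames and has closed graph, and that the dimension depends only on the leaf. Then the dimension is constant and the family is continuous.
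\item Holonomies preserve every parallel field.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The dimension is upper semicontinuous on $\X$ and constant on the leaves, which are dense. So it is constant, and a closed graph then means continuity.

(2) Let $h$ be a holonomy defined near $x$. Choose $\varphi,\psi\in P$ at $x$ and $h(x)$ so that the derivative of $\psi^{-1}h\varphi$ at $0$ is a positive scalar. The same is then true for $f^nhf^{-n}$ in the frames $\varphi^{(n)}$ and $\psi^{(n)}$. Along a subsequence these frames converge to normalized frames at one point. By Proposition~\ref{pr:frames}(3) the two limits differ by a positive scalar, so they are equal. Since $V$ is continuous, $V(\varphi)=\lim V(\varphi^{(n)})=\lim V(\psi^{(n)})=V(\psi)$.
\end{proof}

\section{Stable continua}\label{s:continua}

From now on we assume that $\X$ is not expanding. Stable leaves are locally compact, so one of them contains a continuum with more than one point. The backward iterates of this continuum have arbitrarily large diameter.

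\begin{theorem}\label{th:sim}
Every $h_{x,y}$ is the germ of a similarity $A_{x,y}:W_-(x)\to W_-(y)$.
\end{theorem}

This is Theorem~\ref{th:global}(1). We already know it for $k=1$, so let $k\ge2$ in this section.

\subsection{Shortest chains}
\begin{proposition}\label{pr:C}
Some stable leaf contains a continuum $C$, with more than one point, such that $h_{x,y}$ is the germ of a similarity $A_{x,y}$ for all $x,y\in C$. Each of these similarities is a holonomy on the whole leaf.
\end{proposition}

\begin{proof}
For $\delta\le1$, let $N$ be the least number of steps in a $\delta$-chain, in any leaf, whose ends are at distance at least $1$. Let $x_0,\dots,x_N$ be such a chain. By minimality, every $\delta$-chain with $N$ steps has diameter at most $2$. Choose $m$ with $\lambda^mL\le1$. Applying $f^m$, we see that every $L\delta$-chain with $N$ steps has diameter at most $D=2\lambda^{-m}$. Note that $D$ does not depend on $\delta$. Let $r$ be given by (S2) for this $D$.

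Fix an integer $T$, and take $\delta$ so small that (S1) holds with $R=T+1$. Let $h_i$ be the extension of $h_{x_i,x_{i+1}}$ to $B(x_i,R)$. Let $\sigma$ be a path in $W_-(x_l)$ that starts at $x_l$ and consists of $T$ pieces of diameter less than $r$. We claim that each $h_{x_l,x_i}$ continues along $\sigma$.

Suppose that this holds along the first $t<T$ pieces, and that the image paths $\sigma_i$ stay within distance $t$ of $x_i$. By uniqueness of continuation, $\sigma_{i+1}=h_i\sigma_i$. So the endpoints of the $\sigma_i$ form an $L\delta$-chain, and its diameter is at most $D$. By (S2) all the holonomies continue along the next piece, and the images stay within distance $t+1$ of $x_i$. This proves the claim.

Let $\delta\to0$, and let $C$ be a Hausdorff limit of the chains. By (S2) it is a continuum in one stable leaf and has more than one point. Let $x,y\in C$ be limits of points $x_n,y_n$ of the chains. Write $h_{x_n,y_n}$ in convergent normalized frames, and continue it along radii. By the claim we get conformal maps on balls whose radii tend to infinity, uniformly bounded on each fixed ball. The same holds for the inverse germs $h_{y_n,x_n}$, so these maps are injective on larger and larger balls. By (S2) and (Q4), the germ $h_{x,y}$ is a similarity.

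Finally, fix $R\ge1$ and join $x$ to $y$ by a fine chain in $C$. By (S1) and analyticity, the similarity of each step is a holonomy on the ball of radius $R$ of a normalized frame. It preserves $\mu$ there, so it takes normalized frames to normalized frames. The composition $A_{x,y}$ is thus a holonomy on the ball of radius $R$, and $R$ is arbitrary.
\end{proof}

\subsection{Symmetries of the Margulis measure}
\begin{proof}[Proof of Theorem~\ref{th:sim}]
Let $V_\mu(\varphi)$ be the largest subspace of $\R^k$ whose translations preserve $\varphi^*\mu$. This is a parallel field. We first show that it is not zero.

The continua $f^{-m}C$ also satisfy Proposition~\ref{pr:C}. For large $m$ they contain as many points as we like at mutual distances at least $1$. Carry one normalized frame to all these points by the maps $A_{x,y}$. Since $P$ is compact, we obtain $\varphi_n,\psi_n\in P$ with a common limit, based at points $x_n,y_n$, such that
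\[d_+(x_n,y_n)\ge1,\qquad \psi_n=A_{x_n,y_n}\varphi_n.\]
Here $A_{x_n,y_n}$ is a holonomy on the whole leaf, so $\psi_n^*\mu=\varphi_n^*\mu$. The maps $g_n=\varphi_n^{-1}h_n\psi_n$ of Proposition~\ref{pr:frames}(3) therefore preserve $\varphi_n^*\mu$. They tend to the identity in $C^1$. Also $g_n(0)\ne0$ for large $n$, since $g_n(0)=0$ would mean $[x_n,y_n]=x_n$ and make $d_+(x_n,y_n)$ small.

Fix $M>1$. For each large $n$ choose $m$ so that $\varphi_n^{(m)}=f^m\varphi_n t$ with $t$ comparable to $M|g_n(0)|$. The map $v\mapsto t^{-1}g_n(tv)$ preserves the measure of the frame $\varphi_n^{(m)}$, and its derivative tends to the identity. Passing to a limit in $n$, we find a normalized frame whose measure is invariant under a translation of length comparable to $1/M$. Now let $M\to\infty$. Along a subsequence the frames converge, and the cyclic groups generated by these translations converge to a line. So $V_\mu\ne0$ at some frame.

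By Lemma~\ref{lem:fields}, the field $V_\mu$ has constant positive dimension and is preserved by every holonomy $h$. If $V_\mu=\R^k$, then $\mu$ is a multiple of Lebesgue measure in each frame, and $h$ has constant Jacobian. Otherwise $h$, being conformal, preserves both $V_\mu$ and $V_\mu^\perp$, so it is locally a product of maps of these two spaces. Its conformal factor then depends only on the first variable, and also only on the second. In both cases the conformal factor is locally constant, so $h$ is locally a similarity.
\end{proof}

\section{Holonomy along chains}\label{s:chains}

\subsection{Chains of frames}
For frames $\varphi$ at $x$ and $\psi$ at $y$, write $\varphi\sim_\delta\psi$ if $x$ and $y$ are joined by a $\delta$-chain and $\psi=A_{x,y}\varphi$. This is an equivalence relation.

\begin{lemma}\label{lem:chains}
\begin{enumerate}
\item For small $\delta$, the set $P$ is a union of $\sim_\delta$-classes.
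\item Let $\varphi$ range over a compact set, let $R>0$, and let $\delta$ be small in terms of these. If $\varphi\sim_\delta\psi$ and $g\in\Sim$ satisfies $|g(0)|\le R$, then $\varphi g\sim_{L\delta}\psi g$, by a chain with the same number of steps.
\item If $\varphi_n$ and $\psi_n$ have a common limit, then $\psi_n\sim_{\delta_n}\varphi_ng_n$ by a single step, where $\delta_n\to0$ and $g_n\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S1), the similarity of a short step is a holonomy on a large ball. It preserves $\mu$ there, which gives (1). For (2) we may rescale so that $\varphi\in P$. The frames $\varphi_i$ along the chain are then normalized, and by (S1) the points $\varphi_i(g(0))$ form an $L\delta$-chain with the same similarities. Part (3) follows from Proposition~\ref{pr:frames}(3).
\end{proof}

Define the set of \emph{returns}
\[\Gamma_\delta(\varphi)=\{g\in\Sim\;:\;\varphi\sim_\delta\varphi g\}.\]
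Suppose that $g_1,\dots,g_n\in\Gamma_\delta(\varphi)$ and that all the products $p_i=g_i\cdots g_1$ satisfy $|p_i(0)|\le R$. For small $\delta$, Lemma~\ref{lem:chains}(2) gives $\varphi p_{i-1}\sim_{L\delta}\varphi p_i$. Hence
\begin{equation}\label{eq:prod}
g_n\cdots g_1\in\Gamma_{L\delta}(\varphi),
\end{equation}
however large $n$ is. In the same way $g_1^{-1}\in\Gamma_{L\delta}(\varphi)$ if $|g_1^{-1}(0)|\le R$.

The aim of this section is the following theorem.

\begin{theorem}\label{th:transl}
There are a parallel field $V$ and an open neighborhood $\U_0$ of $1\in\Sim$ with the following property. For all sufficiently small $\delta$ and all $\varphi\in P$, the set $\Gamma_\delta(\varphi)\cap\U_0$ is a dense subset of $V(\varphi)\cap\U_0$.
\end{theorem}

\subsection{Limits of returns}
Put $I(\varphi)=\bigcap_{\delta>0}\overline{\Gamma_\delta(\varphi)}$. By the remarks above, it is a closed subgroup of $\Sim$. It satisfies $I(f\varphi)=I(\varphi)$ and $I(\varphi g)=g^{-1}I(\varphi)g$. Let $G(\varphi)$ be its identity component, and let $\g(\varphi)$ be its Lie algebra, viewed as a space of affine vector fields. Let $V(\varphi)$ be the space of constant fields in $\g(\varphi)$.

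\begin{lemma}\label{lem:G}
The family $V$ is a parallel field. The group $G(\varphi)$ is the semidirect product of $V(\varphi)$ and a connected group of rotations that fix $V(\varphi)^\perp$ pointwise. There is a neighborhood $\U_0$ of $1$ such that $\Gamma_\delta(\varphi)\cap\U_0\subset G(\varphi)$ for all small $\delta$ and all $\varphi\in P$.
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{eq:closed}
\varphi_n\to\varphi,\quad\delta_n\to0,\quad\Gamma_{\delta_n}(\varphi_n)\ni\gamma_n\to\gamma
\quad\Longrightarrow\quad\gamma\in I(\varphi).
\end{equation}
Indeed, Lemma~\ref{lem:chains} gives $g_n\to1$ and $\delta_n'\to0$ with $g_n\gamma_ng_n^{-1}\in\Gamma_{\delta'_n}(\varphi)$. So $I$, $\g$ and $V$ have closed graphs. Thus $V$ is a parallel field, and $\g$ and $V$ are continuous by Lemma~\ref{lem:fields}.

Let $\varphi\in P$ and $\xi\in\g(\varphi)$. The field $v\mapsto\xi(t_nv)$ lies in $\g(\varphi^{(n)})$ and tends to the constant field $\xi(0)$. Since $V(\varphi^{(n)})=V(\varphi)$, continuity gives $\xi(0)\in V(\varphi)$. Applying this at every point of the leaf, we see that all values of $\xi$ lie in $V(\varphi)$. The linear field $\xi-\xi(0)$ belongs to $\g(\varphi)$ too. It is skew-symmetric, because $\varphi I(\varphi)\subset P$ by Lemma~\ref{lem:chains}(1). This gives the description of $G(\varphi)$.

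If the last assertion fails, there are $\varphi_n\to\varphi$ in $P$, numbers $\delta_n\to0$, and $\gamma_n\in\Gamma_{\delta_n}(\varphi_n)\setminus G(\varphi_n)$ with $\gamma_n\to1$. Fix a linear complement $\mathfrak m$ of $\g(\varphi)$. As $\g$ is continuous, we can write $\gamma_n=\exp\xi_n\exp\zeta_n$, where $\xi_n\in\g(\varphi_n)$ and $0\ne\zeta_n\in\mathfrak m$ both tend to zero. Then $\exp\zeta_n\in\overline{\Gamma_{L\delta_n}(\varphi_n)}$. By~\eqref{eq:prod}, its powers $\exp(m\zeta_n)$ with $m|\zeta_n|\le1$ lie in $\overline{\Gamma_{L^2\delta_n}(\varphi_n)}$. By~\eqref{eq:closed}, every limit of $\zeta_n/|\zeta_n|$ lies in $\g(\varphi)$. This is impossible, as such a limit is a unit vector of $\mathfrak m$.
\end{proof}

We take $\U_0$ open and so small that $|g(0)|\le1/2$ and $\|Dg-1\|\le1/2$ on it. We also fix a neighborhood $\U$ of $1$ with $\U\U^{-1}\subset\U_0$.

\begin{lemma}\label{lem:fg}
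Fix $\varphi\in P$ and a small $\delta$.
\begin{enumerate}
\item For every $\psi\sim_\delta\varphi$ there is $g_\psi\in\Gamma_{L\delta}(\varphi)\cap\U$ such that $\psi\sim_{L\delta}\varphi g_\psi$, by a chain whose number of steps is bounded independently of $\psi$.
\item There is a finite symmetric set $H\subset\Gamma_{L\delta}(\varphi)\cap\U_0$ such that every element of $\Gamma_\delta(\varphi)\cap\U$ is a product $h_n\cdots h_1$ of elements of $H$ with all $h_i\cdots h_1\in\U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class of $\varphi$ lies in the compact set $P$. By Lemma~\ref{lem:chains}(3) it contains finitely many frames $\psi_1=\varphi,\psi_2,\dots,\psi_m$ such that each $\psi$ in the class is one $\delta$-step from some $\psi_ig_\psi$ with $g_\psi\in\U$. If $\psi=\varphi\gamma$ with $\gamma\in\U$, we choose $i=1$ and $g_\psi=\gamma$. Fix chains from $\varphi$ to the $\psi_i$. Applying Lemma~\ref{lem:chains}(2) to them proves (1).

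Let $H$ be the set of all $h=g_{\psi'}g_\psi^{-1}$, where $\psi$ and $\psi'$ are in the class and one $\delta$-step apart. For such an $h$, some $\psi_i$ is joined to some $\psi_{i'}h$ by three $L\delta$-steps. By (S3) this leaves finitely many possibilities for $h$. It also shows that $h\in\Gamma_{L\delta}(\varphi)$. Following a chain from $\varphi$ to $\varphi\gamma$ gives (2).
\end{proof}

\subsection{Absence of rotations}
The next lemma is a variant of Carri\`ere's theorem on polynomial local growth~\cite{Ca}. Its proof uses the commutator argument of Bieberbach and Frobenius.

For a word $w=h_n\cdots h_1$ in isometries of a Euclidean space, put $e(w)=\max_i|h_i\cdots h_1(0)|$. Then
\begin{equation}\label{eq:exc}
e(w^{-1})\le e(w)+|w(0)|,\qquad e(w'w)\le\max\{e(w),\,e(w')+|w(0)|\}.
\end{equation}

\begin{lemma}\label{lem:rot}
There is a constant $R_k$ with the following property. Let $H$ be a finite symmetric set of isometries of a Euclidean space $V$ of dimension at most $k$, with $|h(0)|\le1$ and $\|Dh-1\|<1$ for $h\in H$. Suppose that
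\begin{enumerate}
\item no proper affine subspace of $V$ is invariant under $H$;
\item for some $p$, every word $w$ in $H$ of length $n\ge2$ with $e(w)\le R_k$ either equals the identity or satisfies $|w(0)|\ge n^{-p}$.
\end{enumerate}
Then the words with $e(w)\le1$ have only finitely many linear parts.
\end{lemma}

\begin{proof}
Call a family of words \emph{confined} if $e$ is bounded on it by a constant depending only on $k$. We take $R_k$ larger than all such constants below.

Let $\mathcal B$ be the set of values of the words with $e(w)\le1$. Let $V_1$ be the smallest subspace that contains all translations in $\mathcal B\mathcal B^{-1}$ and is invariant under the linear parts of $H$. It has a basis of vectors of length at most $2$, obtained by conjugating such translations by words of length at most $k$. By~\eqref{eq:exc} these vectors are values of confined words. The lattice they generate is $2k$-dense in $V_1$. Its vectors of length at most $4k+3$ are also values of confined words: follow a lattice path close to the straight segment.

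Suppose that the conclusion fails. Consider the graph whose vertices are the cosets $V_1b$ for $b\in\mathcal B$, with edges given by left multiplication by $H$. It is infinite, connected and locally finite. So it contains a ray of distinct vertices $V_1b_i$, with $b_0=1$ and $V_1b_{i+1}=V_1h_ib_i$. Put $\gamma_0=1$ and $\gamma_{i+1}=\tau_ih_i\gamma_i$, where the lattice vector $\tau_i$ is chosen so that $|\gamma_{i+1}(0)|\le2k+1$. Then $|\tau_i|\le4k+3$ and $\gamma_i\in V_1b_i$. The elements $\gamma_i$ are values of confined words of length $O(i)$.

They lie in a compact part of a Lie group, of dimension $q$ say. So for every large $n$ there are distinct $i,l\le n$ such that $g=\gamma_i\gamma_l^{-1}$ is within $O(n^{-1/q})$ of the identity. The linear part $a$ of $g$ is not $1$. Otherwise $b_ib_l^{-1}$ would be a translation, and it would lie in $V_1$.

For $h\in H$ put $c_0=h$ and $c_{m+1}=gc_mg^{-1}c_m^{-1}$. For fixed $m\ge1$, the element $c_m$ is within $O(n^{-m/q})$ of the identity, and its word has length $O(n)$. By~\eqref{eq:exc}, the word $c_1$ is confined and $e(c_{m+1})\le\max\{e(g),e(c_m)\}+o(1)$. So if $m>pq$ and $n$ is large, hypothesis (2) gives $c_m=1$ for every $h\in H$.

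We now use the following observation: if $s$ is orthogonal, $\|s-1\|<1$, and $a$ commutes with $sas^{-1}$, then $a$ commutes with $s$. Indeed, let $U$ be a complex eigenspace of $a$. Then $sU$ is $a$-invariant. If $sU\ne U$, it contains a non-zero vector $su$, with $u\in U$, that is orthogonal to $U$. This contradicts $\|s-1\|<1$.

Applying the observation to $s=Dc_{m-2},\dots,Dc_0$ in turn, we find that $c_1$ is a translation, by a vector $v$ say. Then $c_m$ is the translation by $(a-1)^{m-1}v$. Hence $av=v$.

The axis of $g$ is the set of points $z$ with $g(z)-z\in\ker(a-1)$. It is a non-empty proper affine subspace. Since $av=v$, the isometry $hgh^{-1}=c_1^{-1}g$ has the same axis as $g$. So every $h\in H$ preserves this axis, contrary to (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transl}]
By Lemma~\ref{lem:G} and the definition of $I(\varphi)$, the set $\Gamma_\delta(\varphi)\cap\U_0$ is dense in $G(\varphi)\cap\U_0$. It remains to show that $G(\varphi)=V(\varphi)$.

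The group $G(\varphi)$ acts faithfully on $V(\varphi)$ by isometries. Let $H\subset G(\varphi)$ be given by Lemma~\ref{lem:fg}, for a $\delta$ that is small in terms of $R_k$. It generates a dense subgroup, so it satisfies hypothesis (1) of Lemma~\ref{lem:rot}.

Let $w$ be a word in $H$ of length $n\ge2$ with $e(w)\le R_k$. As in~\eqref{eq:prod}, the frames $\varphi$ and $\varphi w$ are joined by a chain with $O(n)$ steps. If $w(0)=0$, then $w=1$, because $A_{x,x}$ is the identity. Otherwise $x=\varphi(0)$ and $y=\varphi(w(0))$ are distinct points with $d_+(x,y)=O(n)$. For some $m=O(\log n)$ we have $d_+(f^mx,f^my)\le c$, and so $d_-(f^mx,f^my)>c$ by (S3). Thus $|w(0)|/t_m$ is bounded below. Since $t_m$ decays at most exponentially, hypothesis (2) holds.

By Lemmas~\ref{lem:fg}(2) and~\ref{lem:rot}, the elements of $\Gamma_\delta(\varphi)\cap\U$ have finitely many linear parts. They are dense near the identity of $G(\varphi)$, so the rotation group in Lemma~\ref{lem:G} is trivial.
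\end{proof}

\section{Periods}\label{s:periods}

\subsection{The lattice of periods}
Let $\vec W(x)$ be the vector space of translations of $W_-(x)$, with the norm $|\cdot|$ given by the normalized frames at $x$. Let $V(x)\subset\vec W(x)$ be the subspace defined by Theorem~\ref{th:transl}, and let $j$ be its dimension.

For $y\in W_+(x)$ we identify $\vec W(y)$ with $\vec W(x)$ by the linear part of $A_{x,y}$. For points $x,y$ that are close in $\X$ there is also a \emph{local identification}, given by the linear part of $A_{y,[x,y]}$. The local identifications make $\vec W$ a flat vector bundle. Both identifications preserve $V$, by Lemma~\ref{lem:fields}.

Let $S_\delta(x)$ be the set of points joined to $x$ by $\delta$-chains.

\begin{defi}
A vector $v\in V(x)$ is a \emph{$\delta$-period} of $x$ if $x+v\in S_\delta(x)$ and $A_{x,x+v}$ is the translation by $v$.
\end{defi}

Fix $\rho\in(0,1)$ such that all translations of length at most $\rho$ lie in $\U$. Let $\Pi_\delta(x)$ be the group generated by the $\delta$-periods of $x$ of length at most $\rho$.

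In this section a vector is called \emph{short} if its length is bounded by a constant depending only on $(\X,f)$. The number $\delta$ is always small enough for Lemma~\ref{lem:chains}(2) to apply to short vectors. So a short translation carries a $\delta$-chain to an $L\delta$-chain. The symbol $O(\delta)$ stands for $\delta$ times a fixed power of $L$.

\begin{lemma}\label{lem:periods}
\begin{enumerate}
\item A short $\delta$-period of $x$ is an $L\delta$-period of every $y\in S_\delta(x)$, and of $x+u$ for every short $u\in\vec W(x)$.
\item The group $\Pi_\delta(x)$ is finitely generated and dense in $V(x)$.
\item Short elements of $\Pi_\delta(x)$ are $O(\delta)$-periods. Short $\delta$-periods belong to $\Pi_{O(\delta)}(x)$.
\item We have $\Pi_\delta(y)\subset\Pi_{O(\delta)}(x)$ and $\Pi_\delta(x)\subset\Pi_{O(\delta)}(y)$ if $y=x+u$ with $u$ short. The same holds, under the local identification, if $y$ is close enough to $x$ in terms of $\delta$.
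\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be the period. For the first claim, join $y$ to $x$, then $x$ to $x+v$, and then $x+v$ to $y+v$ by a translate of the first chain. For the second, translate the chain from $x$ to $x+v$ by $u$.

(2) This follows from Theorem~\ref{th:transl} and Lemma~\ref{lem:fg}(2), since $H$ now consists of translations.

(3) By the Steinitz lemma, vectors of $\R^k$ of length at most $1$ with sum $v$ can be ordered so that all partial sums are bounded in terms of $k$ and $|v|$. With~\eqref{eq:prod} this gives the first claim. If $v$ is a short $\delta$-period, choose $w\in\Pi_\delta(x)$ with $|v-w|\le\rho$. Then $v-w$ is an $O(\delta)$-period, and the second claim follows.

(4) Combine (1) and (3). In the second case pass through the point $[x,y]$.
\end{proof}

Put $\Lambda(x)=\bigcap_{\delta}\Q\,\Pi_\delta(x)$. This is a finite-dimensional rational subspace of $V(x)$.

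\begin{proposition}\label{pr:Lambda}
The spaces $\Lambda(x)$ are preserved by $f$ and by both identifications. There is $\delta_1>0$ such that $\Lambda(x)=\Q\,\Pi_\delta(x)$ for all $x$ and all $\delta\le\delta_1$.
\end{proposition}

\begin{proof}
The map $f$ takes the $\delta$-periods of $x$ onto the $\lambda\delta$-periods of $fx$, and it changes lengths by a bounded factor. So it preserves $\Lambda$, by Lemma~\ref{lem:periods}(3). By part (4) of that lemma, $\Lambda$ is constant along unstable leaves.

For fixed $x$ the spaces $\Q\,\Pi_\delta(x)$ stabilize as $\delta\to0$. By part (4) again, there is $\delta>0$ such that
\[\Lambda(y)\subset\Q\,\Pi_\delta(y)\subset\Lambda(x)\]
for all $y$ near $x$. Every unstable leaf is dense, so $\dim\Lambda$ is constant and these inclusions are equalities. Compactness gives $\delta_1$. Invariance under $A_{x,y}$ follows by applying a high power of $f$.
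\end{proof}

The spaces $\Lambda(x)\otimes_\Q\R$ thus form a flat vector bundle over $\X$. The map $f$ acts on it by a continuous automorphism $f_*$. Each $\Pi_\delta(x)$ with $\delta\le\delta_1$ is a lattice in the fiber. We choose a continuous norm $\|\cdot\|$ on this bundle. The natural map $\Lambda(x)\otimes_\Q\R\to V(x)$ is onto, and we put
\[E(x)=\ker\bigl(\Lambda(x)\otimes_\Q\R\to V(x)\bigr),\qquad d=\dim E(x).\]
Short elements of $\Lambda(x)$ lie within bounded $\|\cdot\|$-distance of $E(x)$. For a linear Anosov map of the two-torus, $E(x)$ is the stable line.

From now on $\delta$ is fixed, and is so small that every $O(\delta)$ below is less than $\delta_1$. The bounds written $O(1)$ are uniform over $\X$.

\begin{lemma}\label{lem:transport}
For $y\in S_\delta(x)$, the identification by $A_{x,y}$ changes the norm $\|\cdot\|$ by a uniformly bounded factor.
\end{lemma}

\begin{proof}
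Cover $P$ by finitely many sets, say $N$, so small that any two frames $\psi,\psi'$ in one set satisfy $\psi'\sim_\delta\psi g$, by one step, with $g\in\U_0$. If also $\psi\sim_\delta\psi'$, then $g$ is a translation by Theorem~\ref{th:transl}. In that case the identification along the stable leaf coincides with the local one.

Lift a chain from $x$ to $y$ to $P$. From the first frame, pass directly to the last frame of the chain lying in the same set of the cover. Then take one step of the chain, and repeat. This writes the linear part of $A_{x,y}$ as a product of at most $2N$ local identifications.
\end{proof}

\subsection{Coarse coordinates}
\begin{proposition}\label{pr:b}
There are vectors $b(x,y)\in E(x)$, defined for $y\in S_\delta(x)$, such that:
\begin{enumerate}
\item $b(x,z)=b(x,y)+b(y,z)+O(1)$;
\item $b(fx,fy)=f_*b(x,y)+O(1)$;
\item $b(x+u,y+u)=b(x,y)+O(1)$ if $u\in\vec W(x)$, $|u|\le1$, and both sides are defined;
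\item $b$ is bounded on a set of pairs if and only if $d_+$ is bounded on it;
\item every vector of $E(x)$ equals $b(x,y)+O(1)$ for some $y\in S_\delta(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove three statements, each uniform in $x$.
\begin{itemize}
\item[(A)] For $y\in S_\delta(x)$ there is a short $O(\delta)$-period $v$ of $x$ such that $x+v$ is joined to $y$ by an $O(\delta)$-chain with $O(1)$ steps.
\item[(B)] For short $O(\delta)$-periods $v$ of $x$, a bound on $\|v\|$ gives a bound on $d_+(x,x+v)$, and conversely.
\item[(C)] Every vector of $E(x)$ is within $O(1)$ of a short $\delta$-period of $x$.
\end{itemize}
By compactness, it suffices to prove each bound for all $x$ near a given point $x_0$.

At $x_0$, statement (A) is Lemma~\ref{lem:fg}(1) together with Theorem~\ref{th:transl}. A nearby point $x$ is one $\delta$-step from $x_0+u$ with $u$ small. Apply the statement at $x_0$ to $y-u\in S_{L\delta}(x_0)$, and translate back.

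For (B), the periods in question are also $O(\delta)$-periods of $x_0$. At $x_0$ either bound leaves only finitely many vectors $v$: the first because $\Pi_{O(\delta)}(x_0)$ is a lattice, the second by (S3). By (S1) and (S2), a given bound on $d_+(x,x+v)$ passes, with a bounded loss, from $x$ to $x_0$ and back, once $x$ is close enough to $x_0$.

For (C), Lemma~\ref{lem:periods} gives $\delta'>0$ such that the short elements of $\Pi_{\delta'}(x_0)$ are $\delta$-periods of all $x$ near $x_0$. A vector of $E$ is within bounded distance of a point $v'$ of this lattice, and then $|v'|$ is bounded. The lattice is dense in $V$, so subtracting an element of a fixed finite subset of it makes $|v'|\le1$.

Now let $b(x,y)$ be a point of $E(x)$ nearest to a vector $v$ given by (A). Then $b(x,y)=v+O(1)$. If $v'$ is another vector as in (A), possibly with larger constants, then translating by $-v'$ shows that $d_+(x,x+v-v')=O(1)$. So $\|v-v'\|=O(1)$ by (B). Hence any such vector computes $b(x,y)$ up to $O(1)$.

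Suppose that $v$ serves for $(x,y)$ and $w$ for $(y,z)$. Translating the chain from $x+v$ to $y$ by $w$ shows that $v+w$ serves for $(x,z)$. Similarly, $f_*v$ serves for $(fx,fy)$, and $v$ serves for $(x+u,y+u)$. With Lemma~\ref{lem:transport} this proves (1)--(3). Part (4) follows from (B). Part (5) follows from (C), with $y=x+v$.
\end{proof}

\begin{proposition}\label{pr:contr}
We have $\|f_*^ne\|=O(\lambda^n)\|e\|$ for all $e\in E(x)$ and $n\ge0$.
\end{proposition}

\begin{proof}
Let $\|e\|=1$. Choose $y_0=x$ and $y_i\in S_\delta(x)$ with $b(x,y_i)=ie+O(1)$. By Proposition~\ref{pr:b}(1) and~(4), $d_+(y_i,y_{i+1})=O(1)$. Put $q=\lfloor\lambda^{-n}\rfloor$. Then $d_+(f^ny_i,f^ny_{i+q})=O(1)$, and so
\[\|b(f^nx,f^ny_{mq})\|=O(m),\]
uniformly in $n$. On the other hand, by Proposition~\ref{pr:b}(2), this vector differs from $mq\,f_*^ne$ by an amount bounded in terms of $n$ alone. Divide by $mq$ and let $m\to\infty$.
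\end{proof}

\section{Stable components and their closures}\label{s:proofs}

\subsection{An action on the stable leaves}
Put $C(x)=\bigcap_{\varepsilon>0}S_\varepsilon(x)$. Then $f(C(x))=C(fx)$. For $y\in C(x)$ define
\[\beta(x,y)=\lim_{n\to\infty}f_*^n\,b(f^{-n}x,f^{-n}y)\in E(x).\]
By Propositions~\ref{pr:b} and~\ref{pr:contr}, the limit exists and $\beta=b+O(1)$. The errors in Proposition~\ref{pr:b}(1)--(3) vanish in the limit, so
\begin{gather*}
\beta(x,z)=\beta(x,y)+\beta(y,z),\qquad\beta(fx,fy)=f_*\beta(x,y),\\
\beta(x+u,y+u)=\beta(x,y).
\end{gather*}
The last identity holds for all $u\in\vec W(x)$. Indeed, $y+u\in C(x+u)$ by Lemma~\ref{lem:chains}(2), and the backward iterates of $u$ tend to zero.

\begin{proposition}\label{pr:action}
The map $\beta(x,\cdot):C(x)\to E(x)$ is a bijection. Denote its inverse by $e\mapsto x*e$. This defines a free, continuous and proper action of $E\cong\R^d$ on each stable leaf, whose orbits are the connected components. Moreover, for all $e$ and $n\ge0$,
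\begin{equation}\label{eq:equi}
d_+(x,x')\le\lambda^n\delta\quad\Longrightarrow\quad d_+(x*e,x'*e)=O(\lambda^n).
\end{equation}
\end{proposition}

\begin{proof}
If $\beta(y,z)=0$, then $b(f^{-n}y,f^{-n}z)$ is bounded. So $\lambda^{-n}d_+(y,z)$ is bounded, and $y=z$. This proves injectivity.

Given $e\in E(x)$, choose $y_n\in S_\delta(f^{-n}x)$ with $b(f^{-n}x,y_n)=f_*^{-n}e+O(1)$. Then $b(y_n,fy_{n+1})=O(1)$, so $d_+(f^ny_n,f^{n+1}y_{n+1})=O(\lambda^n)$. The points $f^ny_n\in S_{\lambda^n\delta}(x)$ therefore converge to a point $y\in C(x)$, and $d_+(f^{-n}y,y_n)=O(1)$. Hence $b(f^{-n}x,f^{-n}y)=f_*^{-n}e+O(1)$, which gives $\beta(x,y)=e$. The cocycle identity now shows that $*$ is a free action.

Suppose that $d_+(x,x')\le\lambda^n\delta$ and $\|f_*^{-n}(e-e')\|\le1$. The points $f^{-n}(x*e)$ and $f^{-n}(x'*e')$ are joined by a $\delta$-chain, and the value of $b$ on them is $O(1)$. So $d_+(x*e,x'*e')=O(\lambda^n)$. This proves continuity and~\eqref{eq:equi}. Properness follows from Proposition~\ref{pr:b}(4).

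Each orbit $C(x)$ is connected. It is also an intersection of the sets $S_\varepsilon(x)$, which are open and closed in the leaf. So it is a connected component.
\end{proof}

Since $\X$ is not expanding, $d\ge1$. Then $\Lambda\ne0$, and so $j\ge1$.

\begin{proof}[Proof of Theorem~\ref{th:local}]
For an expanding attractor the first assertion holds with $d=0$. Otherwise we use Proposition~\ref{pr:action}. A free proper action of a Lie group on a locally compact metrizable space is a principal bundle~\cite{Pa}. For the group $\R^d$ and a second countable space, the bundle is trivial. So a stable leaf is homeomorphic to $\R^d\times Z$, where $Z$ is the orbit space. The images of the sets $S_\varepsilon(x)$ are open and closed and separate the points of $Z$, so $Z$ is totally disconnected.

In either case consider the set of points of $\X$ that lie over isolated points of $Z$. These are the points at which the stable leaf is locally connected. By the local product structure this set is open and is a union of unstable leaves. All unstable leaves are dense, so it is empty or equal to $\X$. If it equals $\X$, then $\X$ is a manifold. If it is empty, then every $Z$ is locally a Cantor set.
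\end{proof}

\subsection{Solenoids}
\begin{proof}[Proof of Theorem~\ref{th:global}]
Part (1) is Theorem~\ref{th:sim}. Let $\varphi\in P$ be a frame at $x$, and let $\Sigma\subset P$ be the closure of the set $\{A_{x,y}\varphi:y\in C(x)\}$. It projects onto $\overline{C(x)}$.

By Lemma~\ref{lem:chains}(3) and Theorem~\ref{th:transl}, if two frames $\psi,\psi'$ of this set are close, then $\psi'$ is one short stable step from $\psi v$ for a small translation $v\in V(\varphi)$. By continuity the same holds in $\Sigma$. In particular, $\Lambda$, and hence $E$, is the same in the coordinates of all frames of $\Sigma$. For $\psi\in\Sigma$ based at $y$ we may therefore put
\[\psi*e=A_{y,y*e}\psi.\]
These maps commute with translations, because $\beta$ is translation invariant. Together with~\eqref{eq:equi}, this shows that they are uniformly equicontinuous on $\Sigma$. They preserve the dense subset $\varphi*E$, and so they preserve $\Sigma$.

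An abelian group acting equicontinuously on a compact space with a dense orbit has a compact closure that acts simply transitively. So $\Sigma$ is a compact abelian group, on which $E$ acts by a dense group of translations. It is connected because $E$ is. Every $E$-orbit is dense in $\Sigma$, so $\overline{C(z)}=\overline{C(x)}$ for all $z\in\overline{C(x)}$. Thus the closures form a partition.

Next, $\Sigma$ is invariant under $V(\varphi)$. Indeed, a small $v\in V(x)$ is a limit of $\lambda^n\delta$-periods $v_n$. Every point $z'\in S_\delta(z)$ is within $d_+$-distance $O(1)$ of $z*b(z,z')\in C(z)$. Applying this with $z=f^{-n}x$ and $z'=f^{-n}(x+v_n)$, we see that $x+v_n$ is within $O(\lambda^n)$ of $C(x)$. So $\varphi v\in\Sigma$, and the same argument applies at every point of $\Sigma$. It follows that $\Sigma$ is locally the product of $\R^j\times\R^d$ and a totally disconnected compact set. Its dimension is $j+d$.

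Let $\Phi=\{o\in O(k):\Sigma o=\Sigma\}$. If $\psi$ and $\psi o$ both lie in $\Sigma$, then $o\in\Phi$, since $\Sigma$ and $\Sigma o$ are both the closure of the orbit of $\psi o$. So $\overline{C(x)}=\Sigma/\Phi$. The group $\Phi$ acts freely. It is discrete, by the description of close frames of $\Sigma$, and hence finite.

A homeomorphism between compact abelian groups that conjugates a dense group of translations into translations is affine. This applies to the elements of $\Phi$. It also applies to the map $\psi\mapsto\psi^{(1)}=f\psi t_1$, which covers $f$; the factor $t_1$ is constant on $\Sigma$ by Lemma~\ref{lem:chains}(1). This proves (2).

If $j=k$, then $\overline{C(x)}$ contains the dense leaf $W_-(x)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The stable leaves of a locally connected Smale space are connected~\cite[Section~4]{Ne}. They are dense, so $\X$ is not expanding and $\X=\overline{C(x)}=\Sigma/\Phi$. By Theorem~\ref{th:local}, $\X$ is a manifold, so the group $\Sigma$ is a torus. The map $f$ lifts to an affine map of this torus. The lift is expansive, hence hyperbolic. It therefore has a fixed point, which we take as the origin.
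\end{proof}

\end{document}
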